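\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\G}{\Gamma}
\newcommand{\D}{\Delta}
\newcommand{\n}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newtheorem{cor}[lem]{Corollary}

\title{Infinitely many standing waves for the supercritical \\
nonlinear Schr\"odinger equation on three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

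\begin{document}
\maketitle

\noindent{\sc abstract}. Let $(M,g)$ be any closed Riemannian three-manifold which is not simply connected, and let $-\D_g+V$ be invertible. We show that the equation $-\D_g\psi+V\psi=|\psi|^{p-1}\psi$ has infinitely many classical complex-valued solutions for every supercritical exponent $p>5$, except possibly for a universal sequence of exponents tending to infinity. The equation contains no small parameter, and no symmetry or non-degeneracy of the geometry is assumed. The solutions carry a large momentum along a closed curve, and concentrate on shortest non-contractible geodesics. The main step is a complete determination of the resonances of the limit profile, in a regime where perturbation theory does not apply.

\bigskip
\centerline{\bf AMS subject classification: 35B25, 35B33, 35B34, 35J61, 58J05}

\section{Introduction}

This paper deals with the equation
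\begin{equation}\label{eq:P}\tag{$NLS$}
 -\D_g\psi+V\psi=|\psi|^{p-1}\psi\qquad\hbox{on }M,
\end{equation}
where $(M,g)$ is a smooth compact connected Riemannian manifold of dimension three, $V$ is a smooth real function and $\psi$ is complex-valued. Its solutions are the standing waves of the focusing Schr\"odinger equation with a prescribed frequency, which has been absorbed in $V$. They are critical points of
$$
 J(\psi)=\frac12\int_M\left(|\n\psi|^2+V|\psi|^2\right)-\frac1{p+1}\int_M|\psi|^{p+1}.
$$
For $1<p<5$, min-max theory gives infinitely many of them \cite{ar}. For $p>5$ the Sobolev embedding fails, and a basic question is whether this multiplicity survives.

Most of what is known for supercritical exponents is of two kinds. If $M$ has a large isometry group or an isoparametric function, one can reduce the dimension and find infinitely many solutions, see \cite{fpp}, \cite{jb}. Symmetry is also used by Wei and Yan \cite{wy}, whose solutions are indexed by a large integer. Without symmetry, solutions have been constructed when the problem contains a small parameter. This can be the size of a hole \cite{dw}, the distance of $p$ from a higher critical exponent \cite{dmp}, \cite{dpv}, or the constant $\hbar$ in
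\begin{equation}\label{eq:semi}
 -\hbar^2\D_g\psi+V\psi=|\psi|^{p-1}\psi .
\end{equation}

For \eqref{eq:semi}, Ambrosetti, Malchiodi and Ni \cite{amn} conjectured that solutions concentrate on non-degenerate weighted minimal submanifolds along a sequence $\hbar\to0$. This was proved for planar curves in \cite{dkw} and for general submanifolds in \cite{msy}. The work closest to ours is that of Mahmoudi, Malchiodi and Montenegro \cite{mmm1}, \cite{mmm2}, who found complex solutions carrying momentum along a curve. They require $\hbar$ to be small, the curve to be non-degenerate, and the momentum to be small. The last condition is what allows them to locate the resonances of the linearized operator. Waves of high frequency near elliptic closed geodesics have also been studied: Weinstein \cite{we} found exact ones on $S^2$, and approximate ones on general manifolds are built in \cite{acmt}.

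We show here that momentum alone produces concentration, so that the equation can be kept fixed. Let $U$ be the positive radial decaying solution of $-\D U+U=U^p$ in $\R^2$. Then
\begin{equation}\label{eq:fil}
 \Psi(x,y)=e^{ix}U(y),\qquad (x,y)\in\R\times\R^2,
\end{equation}
solves the scale-invariant equation $-\D\Psi=|\Psi|^{p-1}\Psi$. Put
$$
 a=\frac2{p-1},\qquad \delta=1-2a=\frac{p-5}{p-1},\qquad C_0=\frac{p-1}{2(p+1)}\int_{\R^2}U^{p+1}.
$$
If $m$ periods of a rescaled copy of $\Psi$ are laid along a loop of length $L$, the energy is approximately $C_0(2\pi m)^{1-\delta}L^\delta$. For $p>5$ this increases with $L$, which suggests looking near shortest loops.

Linearizing at $\Psi$, we will find exactly two positive resonant wave numbers, $\xi_1(p)\in(1,2)$ and $\xi_2(p)>2$. We will also see that the set
$$
 \Sigma=\{p>5\;:\;\xi_2(p)\in\Z\}
$$
is a sequence tending to infinity (Proposition \ref{p:model}). It depends neither on $(M,g)$ nor on $V$. Our main result is the following.

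\begin{thm}\label{t:main}
Let $(M,g)$ be a closed three-manifold which is not simply connected, and let $L$ be the length of its shortest non-contractible loops. Suppose that $-\D_g+V$ is invertible, or that $V\equiv0$. Let $p\in(5,\infty)\setminus\Sigma$. Then, for all $m$ in an infinite set of positive integers with bounded gaps, \eqref{eq:P} has a solution $\psi_m\in C^2(M;\C)$ such that, as $m\to\infty$,
\begin{equation}\label{eq:energy}
 J(\psi_m)=\left(C_0L^\delta+o(1)\right)(2\pi m)^{\frac4{p-1}}.
\end{equation}
Moreover there are embeddings $\g_m:\R/2\pi\Z\to M$, approaching in $C^\infty$ the set of shortest non-contractible geodesics, for which
\begin{equation}\label{eq:prof}
 \psi_m=k_m^{a}\left[e^{ims}\,U\big(k_m\,{\rm dist}(\cdot,\g_m)\big)+o(1)\right],\qquad k_m=\frac{2\pi m}L,
\end{equation}
uniformly on $M$. Here $s$ is the parameter of a nearest point of $\g_m$.
\end{thm}

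The same proof applies near a non-degenerate geodesic, that is, one without non-trivial periodic normal Jacobi fields. No condition on the topology or on the Morse index is needed.

\begin{thm}\label{t:nd}
Let $(M,g)$ be a compact three-manifold, with Dirichlet conditions on $\pa M$ if this is non-empty, and let $V$ and $p$ be as above. Let $\G$ be a simple non-degenerate closed geodesic of length $L$ in the interior of $M$. Then the conclusion of Theorem \ref{t:main} holds, with $\g_m$ approaching $\G$.
\end{thm}

\begin{rem}
(a) By the Poincar\'e conjecture, proved by Perelman, Theorem \ref{t:main} covers every metric on every closed three-manifold other than $S^3$. On $S^3$, Theorem \ref{t:nd} covers an open and dense set of metrics, since generically the prime closed geodesics are non-degenerate \cite{an} and simple \cite{ra}.

(b) A rescaling turns \eqref{eq:semi} into \eqref{eq:P} with potential $\hbar^{-2}V$. For $V>0$ we thus obtain infinitely many solutions of \eqref{eq:semi} for each $\hbar>0$. In the terms of \cite{mmm1}, their profile is a limit of the second root of the amplitude equation, which is set aside in Remark 2.2 there.

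(c) The solutions are not multiples of real functions. We make no claim about real solutions, about exponents in $\Sigma$, or about higher dimensions.
\end{rem}

If $K>0$ and $f=K^{-1/(p-5)}$, the substitution $\psi=f\tilde\psi$ turns $-\D_g\psi+V\psi=K|\psi|^{p-1}\psi$ into \eqref{eq:P}, with metric $f^4g$ and potential $f^{-5}(-\D_g+V)f$. Invertibility of the linear part is preserved. In particular we have the following Euclidean consequence.

\begin{cor}
Let $\Omega\subset\R^3$ be a smooth bounded domain, let $K$ be smooth and positive on $\overline\Omega$, and let $p\in(5,\infty)\setminus\Sigma$. If the metric $K^{-4/(p-5)}dx^2$ has a simple non-degenerate closed geodesic in $\Omega$, then $-\D\psi=K|\psi|^{p-1}\psi$ has classical complex solutions of arbitrarily large energy which vanish on $\pa\Omega$.
\end{cor}

We follow the scheme of \cite{mmm1}, \cite{mmm2} in first building very accurate approximate solutions and then inverting the linearized operator. Three difficulties are new.

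The first is that the real and imaginary parts of a perturbation of $\Psi$ are coupled at order one. For wave numbers in $(0,1)$ the linearized operator is not monotone in the wave number, so resonances of any order of degeneracy could occur, and the integer $m$ is our only parameter for avoiding them. We prove, with explicit comparison functions, that there are none in this range.

The second is that at wave number $1$ the essential spectrum reaches zero. The corresponding perturbations do not decay exponentially and interact with the whole manifold. We therefore do not localize the linear problem, and count its negative eigenvalues by Dirichlet--Neumann bracketing.

The third is that the shortest geodesics may form a degenerate set of unknown structure. We solve the equation for a finite-dimensional family of conformal metrics, and recover $g$ by a minimization. Penalizing finitely many moments of a submanifold is an idea borrowed from White \cite{wh}.

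Section \ref{s:red} is devoted to the reduced functional and Section \ref{s:as} to the approximate solutions. In Section \ref{s:model} we analyze the linearization at $\Psi$, and in Section \ref{s:proof} we prove the theorems. Some inequalities for $U$ are postponed to the Appendix.

\begin{center}{\bf Notation and conventions}\end{center}

\noindent We write $\e=1/m$, $R=(\log m)^2$ and $W=U^{p-1}$. We let $\chi_R(y)=\chi(|y|/R)$ be a smooth cutoff, equal to $1$ on $B_{R/2}\subset\R^2$ and compactly supported in $B_R$. Scalar products of complex functions are real. The positive constants $c,C$ may change from line to line.

We use the following known facts, see \cite{kw}, \cite{cgnt}. The function $U$ is unique and decreasing. It equals $cK_0(r)(1+O(e^{-r}))$ at infinity, where $K_0$ is the modified Bessel function, and this expansion can be differentiated. The operator $L_-=-\D+1-W$ is non-negative, with kernel $\R U$. The operator $L_+=-\D+1-pW$ has exactly one negative eigenvalue, with radial eigenfunction, and its kernel is spanned by $\pa_1U,\pa_2U$. Finally, Pohozaev's identity gives $\int|\n U|^2=\frac{p-1}2\int U^2$.

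\section{Study of the reduced functional}\label{s:red}

Given a smooth map $\Phi:M\to\R^d$ and $\mu\in\R^d$, let $g_\mu=e^{2\mu\cdot\Phi}g$. For an embedding $\g:\R/2\pi\Z\to M$, for $t\in\R^d$ and $\Lambda>0$, define
$$
 E(\g,\mu)=C_0\int_0^{2\pi}|\g'|_{g_\mu}^{\delta}\,ds,\qquad
 E_t(\g,\mu)=E(\g,\mu)-\mu\cdot t-\frac{|\mu|^2}{2\Lambda}.
$$
Since $0<\delta<1$, the Euler equation in $\g$ is a second order system with invertible leading coefficient. Among the parametrizations of a given oriented curve $\G$, the functional $E$ is maximal at those of constant speed. This maximum is non-degenerate up to translations in $s$, and its value is
$$
 G(\G,\mu)=C_0(2\pi)^{1-\delta}\,{\rm Length}_{g_\mu}(\G)^\delta .
$$

In the setting of Theorem \ref{t:main}, let $\cK$ be the compact set of unparametrized non-contractible geodesics of length $L$. They are simple: a self-intersection would split such a curve into two shorter loops, one of them non-contractible. Let $G_*=C_0(2\pi)^{1-\delta}L^\delta$.

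\begin{pro}\label{p:red}
There exist $d,\Phi,\Lambda$, a bounded open set $\cU\subset\R^d$ and, for $t$ near $\overline\cU$, critical points $(\g_t,\mu_t)$ of $E_t$ with the following properties.

(a) $\g_t$ is an embedded geodesic of $g_{\mu_t}$ with constant speed. The pair $(\g_t,\mu_t)$ is defined up to the changes $s\mapsto\pm s+s_0$, and locally it can be chosen smooth in $t$. The kernel of the Hessian of $E_t$ is spanned by $(\g_t',0)$.

(b) The function $e_0(t)=E_t(\g_t,\mu_t)$ satisfies $e_0\geq G_*$ on $\overline\cU$. Equality holds exactly on a non-empty compact subset of $\cU$, on which $\mu_t=0$ and the image of $\g_t$ belongs to $\cK$.

Moreover $\sup_{\cU}|\mu_t|$ can be taken arbitrarily small.
\end{pro}

\begin{pf}
Let $\cT(\G)=\pa_\mu G(\G,0)$. This is $\delta G(\G,0)$ times the average of $\Phi$ on $\G$. At $\G\in\cK$, its derivative along a normal field $\zeta$ is a positive multiple of $\int_\G d\Phi(\zeta)$.

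The pairs $(\G,\zeta)$, with $\G\in\cK$ and $\zeta$ a periodic normal Jacobi field of unit norm, form a compact set. We can therefore choose $\Phi$ so that $d\cT(\zeta)\neq0$ for all of them. Then $\cT$ is locally injective on $\cK$. Indeed, if two sequences of distinct geodesics with equal values of $\cT$ had the same limit, their normalized difference would subconverge to a Jacobi field in $\ker d\cT$. The pairs of distinct elements of $\cK$ not separated by $\cT$ thus form a compact set. Adding finitely many components to $\Phi$, we make $\cT$ injective on $\cK$.

Fix $\Lambda$ so small that $G(\G,\mu)-|\mu|^2/(2\Lambda)$ is uniformly concave for $|\mu|\le1$ and $\G$ near $\cK$. When $|\cT(\G)-t|$ is small, the maximum
$$
 G_t(\G)=\max_{|\mu|\le1}\Big\{G(\G,\mu)-\mu\cdot t-\frac{|\mu|^2}{2\Lambda}\Big\}
$$
is attained at a single point $\mu=O(|\cT(\G)-t|)$, and
\begin{equation}\label{eq:Gt}
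 c|\cT(\G)-t|^2\le G_t(\G)-G(\G,0)\le C|\cT(\G)-t|^2 .
\end{equation}
The second variation of length at $\G_0\in\cK$ is non-negative, and $d\cT$ is injective on its kernel. Hence $\G_0$ is a non-degenerate minimum of $G_{\cT(\G_0)}$. For $t$ near $\cT(\G_0)$, the implicit function theorem gives a unique critical point $\G_t$ of $G_t$ near $\G_0$, again non-degenerate. Since $\cT$ is a homeomorphism of $\cK$ onto its image, these local families agree on a small neighborhood of $\cT(\cK)$. Let $\cU$ be a smaller neighborhood.

We let $\mu_t$ be the maximum point defining $G_t(\G_t)$, and we parametrize $\G_t$ with constant $g_{\mu_t}$-speed. The parametrization, $\mu$ and $\G$ have been eliminated one after the other at non-degenerate critical points, up to translations in $s$. This gives (a). Since $\G_t$ is non-contractible, (b) follows from \eqref{eq:Gt}, the compact set being $\cT(\cK)$.
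\end{pf}

If $-\D_g+V$ is invertible, we take $\cU$ so small that the same holds for $g_{\mu_t}$, $t\in\overline\cU$. For Theorem \ref{t:nd} we take $d=0$. There are then no variables $t,\mu$, and (a) is the non-degeneracy of $\G$.

\section{Approximate solutions}\label{s:as}

Let $J_\mu$ be the energy for the metric $g_\mu$, and let
$$
 S_\mu(\psi)=-\D_{g_\mu}\psi+V\psi-|\psi|^{p-1}\psi
$$
be its $L^2$ gradient. We fix a large integer $N$. The letter $D$ denotes exponents, possibly different from line to line, which do not depend on $N$. A quantity is called {\em negligible} if it is $O(\e^{N-D})$, functions being measured in $L^2(M)$.

\subsection{Expansion near an arbitrary curve}

Let $\g$ be a smooth embedding. With respect to $g_\mu$, let $\rho(s)$ be its speed, $\tau$ its unit tangent, and $Y_1,Y_2$ an orthonormal normal frame, parallel for the normal connection. After one turn the frame is changed by a matrix in $O(2)$, the holonomy. We use the coordinates
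$$
 (x,y)\mapsto\exp_{\g(s)}\big(\e\rho(s)(y_1Y_1+y_2Y_2)\big),\qquad s=\e x,\quad |y|<R,
$$
on a tube $\cD$ around $\g$. There $g_\mu=(\e\rho)^2\hat g$, and $\hat g$ has an expansion in powers of $\e$ whose coefficients are smooth in $s$ and polynomial in $y$. If ${\bf H}$ is the curvature vector, the coefficient of $\e$ is linear in $(\rho',{\bf H})$, and
\begin{equation}\label{eq:metric}
 \hat g=dx^2+|dy|^2+O\big(\e(|\rho'|+|{\bf H}|)|y|+\e^2|y|^2\big).
\end{equation}

For a vector field $X=X^0\tau+X^1Y_1+X^2Y_2$ along $\g$ we set
$$
 Z[X]=iX^0U+X^1\pa_1U+X^2\pa_2U,\qquad
 \cZ[X]=\frac{\e^{-a-1}\rho^{-5/2}}{\sqrt{\det\hat g}}\,\chi_R\,e^{ix}Z[X].
$$
For fixed $s$, the functions $Z[X]$ form the kernel of the operator $u+iv\mapsto L_+u+iL_-v$. The normalization of $\cZ$ is chosen so that
\begin{equation}\label{eq:pair}
 \langle\cZ[X],\phi\rangle=\e^{\frac32-a}\iint\chi_R\,{\rm Re}\big(\overline{Z[X]}\,\hat\phi\big)\,dx\,dy,
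 \qquad\hbox{where }\ \phi=(\e\rho)^{-\frac12}e^{ix}\hat\phi .
\end{equation}

\begin{lem}\label{l:exp}
There are functions $w_l(s,y)$, vector fields $\lambda_l$ along $\g$ and vectors $b_l\in\R^d$, independent of $\e$ and depending smoothly on $\mu$ and on finitely many derivatives of $\g$, such that
$$
 \psi_{\g,\mu}=(\e\rho)^{-a}e^{ix}\chi_R\Big(U+\sum_{l=1}^N\e^lw_l\Big)
$$
satisfies, up to negligible terms,
\begin{equation}\label{eq:exp}
 S_\mu(\psi_{\g,\mu})=\cZ\Big[\sum_{l=0}^{N-1}\e^l\lambda_l\Big],\qquad
 \e^{1-\delta}(\pa_\mu J_\mu)(\psi_{\g,\mu})=\sum_{l=0}^{N-1}\e^lb_l .
\end{equation}
The errors remain negligible after one differentiation along a smooth family $(\g,\mu)$. The function $w_1$ is linear in $(\rho',{\bf H})$, and
\begin{equation}\label{eq:lead}
 b_0=\pa_\mu E,\qquad
 \int_0^{2\pi}\rho^{-a-\frac12}\langle Z[\lambda_0],Z[X]\rangle_{L^2(\R^2)}\,ds=-\pa_\g E[X]\quad\hbox{for all }X.
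\end{equation}
\end{lem}

\begin{pf}
Let $\mathcal C$ be the class of smooth functions of $(s,y)$ each of whose derivatives is bounded by $U$ times a polynomial in $|y|$. On the orthogonal complements of their kernels, the operators $L_\pm^{-1}$ preserve $\mathcal C$. This follows from elliptic estimates and the maximum principle, because $L_\pm(r^{l+1}U)\ge r^lU$ for large $r$.

For $\psi=(\e\rho)^{-a}e^{ix}w(s,y)$, and disregarding the cutoff, the equation $S_\mu(\psi)=\cZ[\lambda]$ has the formal expansion
$$
 -\D_yw+w-|w|^{p-1}w+\sum_{l\ge1}\e^lP_lw=\frac{\e\rho^{a-\frac12}}{\sqrt{\det\hat g}}\,Z[\lambda].
$$
The $P_l$ are differential operators in $(s,y)$ with coefficients polynomial in $y$. The nonlinear term is $U^p$ times a function of $w/U$ which is smooth near $1$, so its Taylor coefficients lie in $\mathcal C$. At order $\e^l$ we find
$$
 L_+{\rm Re}\,w_l+iL_-{\rm Im}\,w_l=\rho^{a-\frac12}Z[\lambda_{l-1}]+F_l,
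$$
where $F_l\in\mathcal C$ is determined by the previous steps. There is a unique solution $(w_l,\lambda_{l-1})$ with $w_l(s,\cdot)$ orthogonal to the kernel. By uniqueness it is independent of the frame, hence globally defined. The term $F_1=-P_1U$ is linear in $(\rho',{\bf H})$.

On $B_R$ we have $w/U=1+O(\e R^C)$, so Taylor's formula applies there. The cutoff produces errors smaller than every power of $\e$, and a derivative with respect to $(\g,\mu)$ costs at most a fixed power of $\e$. This proves the first formula in \eqref{eq:exp}. The second follows by expanding
$$
 \pa_\mu J_\mu(\psi)=\int_M\Phi\Big(\frac12|\n\psi|^2+\frac32V|\psi|^2-\frac3{p+1}|\psi|^{p+1}\Big).
$$
We get $b_0=\pa_\mu E$ because $(\frac12-\frac3{p+1})\int U^{p+1}=\delta C_0$.

Finally, integration in $(s,y)$ gives
\begin{equation}\label{eq:JE}
 \e^{1-\delta}J_\mu(\psi_{\g,\mu})=E(\g,\mu)+O(\e),
\end{equation}
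in the $C^1$ sense along smooth families. When $\g$ moves with velocity $X$, the derivative of $\psi_{\g,\mu}$ is $-(\e\rho)^{-a-1}e^{ix}\big(Z[X]+O(\e(1+|y|)^CU)\big)$, up to terms due to the cutoff. Differentiating \eqref{eq:JE} and using \eqref{eq:pair} and \eqref{eq:exp}, we obtain the last identity in \eqref{eq:lead}.
\end{pf}

\subsection{Adjusting the curve and the metric}

Let $t\in\overline\cU$, let $X$ be a smooth vector field on $M$, and let $\sigma$ be a small real number. We look for $\mu$, for $\nu\in\R$ and for $\g=\exp^g_{\g_t}\zeta$, with $\int g(\zeta,\g_t')\,ds=0$, such that
\begin{equation}\label{eq:formal}
 \sum_l\e^l\lambda_l(\g,\mu)=\sigma X\circ\g+\nu\tau,\qquad
 \sum_l\e^lb_l(\g,\mu)=t+\frac\mu\Lambda .
\end{equation}
By \eqref{eq:lead}, for $\e=\sigma=\nu=0$ this is the Euler equation of $E_t$, solved by $(\g_t,\mu_t)$. Its linearization in $(\zeta,\mu,\nu)$ is an isomorphism between H\"older spaces of any order. Indeed, by Proposition \ref{p:red}(a), the constraint on $\zeta$ removes the kernel and the unknown $\nu$ covers the cokernel.

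The implicit function theorem thus solves \eqref{eq:formal} for $\e=0$ and $\sigma$ small. The coefficients of $\e,\dots,\e^{N-1}$ in $(\zeta,\mu,\nu)$ are then found successively by inverting the linearization. In this way \eqref{eq:formal} holds up to $O(\e^N)$, and all coefficients are smooth in $(t,\sigma)$.

For $\sigma=0$, call the result $(\bar\g,\bar\mu,\bar\nu)$, and put $\bar\psi=\psi_{\bar\g,\bar\mu}$. From now on the coordinates and $\cZ$ refer to $(\bar\g,\bar\mu)$. Define
$$
 \mathcal F_t(\phi,\mu,\nu)=\Big(S_\mu(\bar\psi+\phi)-\nu\cZ[\tau],\ \ \e^{1-\delta}(\pa_\mu J_\mu)(\bar\psi+\phi)-t-\frac\mu\Lambda\Big).
$$
This maps $H^2(M;\C)\times\R^d\times\R$ to $L^2(M;\C)\times\R^d$, with Dirichlet conditions understood if $\pa M\ne\emptyset$. Let $\mathcal F'$ be its differential at $(0,\bar\mu,0)$.

\begin{pro}\label{p:app}
The following hold uniformly for $t\in\overline\cU$ and for $X$ in a bounded subset of $C^\infty$.

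(a) $\mathcal F_t(0,\bar\mu,0)$ is negligible.

(b) Up to negligible terms, the vector $(\cZ[X\circ\bar\g],0)$ and the vectors $(0,b)$, $|b|=1$, are images under $\mathcal F'$ of elements of norm $O(\e^{-D})$.

(c) In $\cD$ one has $\hat g=dx^2+|dy|^2+O(\e^2(1+|y|^2))$ and
$$
 \bar\psi=(\e\rho)^{-a}e^{ix}\chi_RU\big(1+O(\e^2(1+|y|)^C)\big),\qquad \rho'=O(\e).
$$
\end{pro}

\begin{pf}
Phase invariance gives $\langle S_\mu(\psi),i\psi\rangle=0$ for all $\psi$, whereas $\langle\cZ[\tau],i\bar\psi\rangle\ge c\e^\delta$. Hence $\bar\nu$ is negligible, and (a) follows from \eqref{eq:exp} and \eqref{eq:formal}. Differentiating the same relations in $\sigma$ and in $t$ at $\sigma=0$ gives (b); the derivative of $\cZ[\tau]$ appears only multiplied by $\bar\nu$. Finally $(\bar\g,\bar\mu)=(\g_t,\mu_t)+O(\e)$, so that $\rho'$, ${\bf H}$ and $w_1$ are of order $\e$. With \eqref{eq:metric}, this yields (c).
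\end{pf}

\section{Study of the model operator}\label{s:model}

For a perturbation $e^{ix}(u+iv)$ of \eqref{eq:fil}, the second variation of the energy is
\begin{equation}\label{eq:Q0}
 \iint|\n_yu|^2+|\n_yv|^2+(u_x-v)^2+(v_x+u)^2-W(pu^2+v^2).
\end{equation}
On the Fourier mode $e^{i\xi x}$, after multiplying the coefficient of $v$ by $i$, this becomes the Hermitian extension of
$$
 Q_\xi(f)=\int_{\R^2}|\n f|^2+(1+\xi)^2f_+^2+(1-\xi)^2f_-^2-W(pu^2+v^2),
$$
where $f=(u,v)$ and $f_\pm=(u\pm v)/\sqrt2$. Changing the sign of $\xi$ amounts to changing that of $v$, so we take $\xi\ge0$. The associated operator is
$$
 H_\xi=\begin{pmatrix}L_++\xi^2&2\xi\\2\xi&L_-+\xi^2\end{pmatrix},
$$
with essential spectrum $[(1-\xi)^2,\infty)$. To include $\xi=1$ we work in the space $\cH_\xi$ with norm
$$
 \|f\|_\xi^2=\int|\n f|^2+(1+\xi)^2f_+^2+(1-\xi)^2f_-^2+(1+|y|)^{-3}|f|^2 .
$$
Smooth compactly supported pairs are dense in $\cH_\xi$. For $\xi=1$ one sees this by truncating $f_-$ and using logarithmic cutoffs.

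\subsection{The resonant wave numbers}

\begin{pro}\label{p:model}
Let $p\ge5$.

(a) For $\xi>0$, one has $Q_\xi(f)>0$ for every non-zero $f\in\cH_\xi$ with $\int uU^p=\int(u-v)U=0$.

(b) For $0<\xi\le1$, $Q_\xi$ is negative definite on a two-dimensional space of radial compactly supported pairs.

(c) There are $1<\xi_1<2<\xi_2$ such that, for $\xi>1$, $H_\xi$ has a kernel exactly when $\xi\in\{\xi_1,\xi_2\}$. This kernel is radial and one-dimensional. For $\xi$ near $\xi_i$, the corresponding eigenvalue has modulus at least $c|\xi-\xi_i|$.

(d) For small $\xi$, the three eigenvalues issuing from $\ker H_0$ are $\delta\xi^2+O(\xi^3)$, which is double, and $-\delta\xi^2+O(\xi^3)$, which has a radial eigenfunction.

(e) $\xi_2$ is real-analytic in $p\in[5,\infty)$ and $\xi_2^2>p+3$. Hence $\Sigma$ is a sequence tending to infinity.
\end{pro}

For the proof we set
$$
 h=-\frac{U'}U,\qquad\kappa=h-\frac1{2r},\qquad d\omega=U^2r\,dr,\qquad \mathcal L=-\frac{d^2}{dr^2}+2\kappa\frac d{dr}.
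$$
The equation for $U$ reads
\begin{equation}\label{eq:ric}
 h'=h^2-\frac hr-1+W,\qquad\hbox{or}\qquad\kappa'=\kappa^2-1+W+\frac1{4r^2}.
\end{equation}
Differentiating, we get
\begin{equation}\label{eq:ric2}
 \mathcal Lh+\frac h{r^2}=(p-1)Wh,\qquad \mathcal L\kappa=(p-1)W\Big(\kappa+\frac1{2r}\Big)+\frac1{2r^3}.
\end{equation}
In the angular mode $\ell$, write the radial factors of $u,v$ as $U\alpha,U\beta$. Up to a positive constant, on compactly supported pairs $Q_\xi$ equals
\begin{equation}\label{eq:Qab}
 \int_0^\infty\Big[\alpha'^2+\beta'^2+\Big(\xi^2+\frac{\ell^2}{r^2}\Big)(\alpha^2+\beta^2)+4\xi\alpha\beta-(p-1)W\alpha^2\Big]d\omega .
\end{equation}
We also put $z=\xi r$, denote $d/dz$ by a dot, and let
$$
 q(z)=\cosh z-\frac{\sinh z}z .
$$
For $z>0$ one has $0<q<\sinh z$, \ $\dot q=\sinh z-q/z>0$ \ and \ $\ddot q=(1+2z^{-2})q$.

\medskip

\noindent{\bf Proof of (a) for $\ell\ge1$.} The form increases with $\ell$, and also with $\xi$ when $\xi\ge1$. So we may assume $\ell=1$ and $\xi\le1$. Let
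$$
 \alpha_*=h\cosh z-\frac\xi2\sinh z,\qquad \beta_*=\sinh z-\frac\xi2\,q .
$$
Both are positive, the first by Lemma \ref{l:U}(b). With $\mathcal M=\mathcal L+r^{-2}+\xi^2$, formulas \eqref{eq:ric} and \eqref{eq:ric2} give
$$
 \big(\mathcal M-(p-1)W\big)(h\cosh z)=\Big(2-2W+\frac hr\Big)\xi\sinh z,
$$
$$
 \mathcal M\sinh z=2\kappa\xi\cosh z+\frac{\sinh z}{r^2},\qquad \mathcal Mq=2\kappa\xi\dot q-\frac q{r^2}.
$$
Combining these, we find
\begin{align*}
 F_1&:=\mathcal M\alpha_*-(p-1)W\alpha_*-2\xi\beta_*=\xi^2(1-\kappa)\,q+\frac{p-5}2\,\xi W\sinh z,\\
 F_2&:=\mathcal M\beta_*-2\xi\alpha_*=\xi^2(1-\kappa)\,\dot q+\frac{\xi q}{2r^2}.
\end{align*}
By Lemma \ref{l:U}(a), $F_1$ and $F_2$ are positive. For $\alpha=\alpha_*\varphi_1$ and $\beta=-\beta_*\varphi_2$, with $\varphi_i\in C_c^\infty(0,\infty)$, integration by parts turns \eqref{eq:Qab} into
$$
 \int\Big[\alpha_*^2\varphi_1'^2+\beta_*^2\varphi_2'^2+2\xi\alpha_*\beta_*(\varphi_1-\varphi_2)^2+\alpha_*F_1\varphi_1^2+\beta_*F_2\varphi_2^2\Big]d\omega .
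$$
By density and Fatou's lemma, this is a lower bound for $Q_\xi$ on the whole mode. Hence $Q_\xi$ is strictly positive there.

\medskip

\noindent{\bf Proof of (a) for $\ell=0$.} We use a weighted Poincar\'e inequality in the form due to Chen and Wang \cite{cw}. Let $w>0$ be integrable with respect to $\omega$. Let $\Theta>0$ vanish at $0$ and at $\infty$, and suppose that $\varphi_*=-\Theta'/(wU^2r)$ has positive derivative. Then
\begin{equation}\label{eq:CW}
 \int\varphi^2w\,d\omega\le\int\frac{\Theta}{\varphi_*'}\,\varphi'^2\,dr\qquad\hbox{whenever }\int\varphi\,w\,d\omega=0 .
\end{equation}
To see this, integrate the inequality
$$
 (\varphi(r_2)-\varphi(r_1))^2\le(\varphi_*(r_2)-\varphi_*(r_1))\int_{r_1}^{r_2}\frac{\varphi'^2}{\varphi_*'}\,dr
$$
over $r_1<r_2$ with respect to $w\,d\omega\otimes w\,d\omega$, and use $\int_r^\infty\varphi_*w\,d\omega=-\int_0^r\varphi_*w\,d\omega=\Theta(r)$.

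Let $A=\alpha+\beta$ and $B=\alpha-\beta$. The two constraints are $\int W\alpha\,d\omega=\int B\,d\omega=0$. We first take $w=1$ and $\Theta=-rU'$, for which $\varphi_*=(1-W)/U$. This gives
\begin{equation}\label{eq:P1}
 \int B^2d\omega\le\int\frac{B'^2}{1+(p-2)W}\,d\omega .
\end{equation}
Next we take $w=(p-1)W$ and $\Theta=r^2U^k$, where $\eta=\frac1{p+1}$ and $k=p+1-\eta$. Now $\varphi_*=(krh-2)U^{-\eta}/(p-1)$ and $\varphi_*'=rU^{-\eta}\Pi/(p-1)$, with
\begin{equation}\label{eq:Pi}
 \Pi=k(h^2-1+W)+\eta\Big(kh^2-\frac{2h}r\Big).
\end{equation}
Lemma \ref{l:U}(d) states that $\Pi>(p-1)W+\frac23$. Therefore
\begin{equation}\label{eq:P2}
 \int(p-1)W\alpha^2d\omega\le\int\theta\,\alpha'^2d\omega,\qquad\theta=\frac{(p-1)W}\Pi<1 .
\end{equation}

The form \eqref{eq:Qab} can be written as
\begin{equation}\label{eq:QAB}
 \frac12\int\big[A'^2+B'^2+(\xi^2+2\xi)A^2+(\xi^2-2\xi)B^2\big]d\omega-\int(p-1)W\alpha^2d\omega .
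\end{equation}
Set $\varsigma=\frac{(p-2)W}{1+(p-2)W}$. We have $\xi^2-2\xi\ge-1$ and $4\alpha'^2\le(1+\varsigma^{-1})(A'^2+\varsigma B'^2)$. By \eqref{eq:P1} and \eqref{eq:P2}, the quantity \eqref{eq:QAB} is at least
$$
 \frac12\int\Big[1-\frac1\Pi\Big((p-1)W+\frac{p-1}{2(p-2)}\Big)\Big](A'^2+\varsigma B'^2)\,d\omega .
$$
The bracket is positive because $\frac{p-1}{2(p-2)}\le\frac23$. The constraints are continuous on $\cH_\xi$, so this bound again extends by density. It vanishes only if $A$ and $B$ are constant, and then the constraints force $f=0$.

\medskip

\noindent{\bf Proof of (b).} Let $Y=\sinh z$ and $\sigma=\frac{p-1}2\ge2$. Consider the radial pairs
$$
 (\alpha_0,\beta_0)=(\kappa Y,\,-\cosh z),\qquad(\alpha_1,\beta_1)=(1,\,-2/\xi).
$$
Both satisfy $(\mathcal L+\xi^2)\beta+2\xi\alpha=0$. By \eqref{eq:ric} and \eqref{eq:ric2}, they also satisfy $(\mathcal L+\xi^2-2\sigma W)\alpha_i+2\xi\beta_i=-n_i$, with
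$$
 n_0=W\Big(2Y'-\frac{\sigma Y}r\Big)+\frac{rY'-Y}{2r^3},\qquad n_1=2\sigma W+4-\xi^2 .
$$
The corresponding pairs $f_0,f_1$ belong to $\cH_\xi$, and we may integrate by parts. For $\xi=1$ this is because $(f_0)_+=O(r^{-5/2})$, $(f_0)_-=O(r^{-1/2})$ and $\n f_0=O(r^{-3/2})$. Omitting a factor $2\pi$, we get $Q_\xi(f_1)=-\int n_1\,d\omega<0$ and, for $b\in\R$,
$$
 -Q_\xi(f_0+bf_1)=\int(\kappa Yn_0+2bn_0+b^2n_1)\,d\omega .
$$
By density it is enough to prove that this is positive.

We remove $\kappa$ with the integration by parts formulas
$$
 \int\kappa\varphi\,d\omega=\frac12\int\varphi'\,d\omega,\qquad
 \int\kappa W\varphi\,d\omega=\frac1{2\sigma+2}\int W\Big(\varphi'-\frac{\sigma\varphi}r\Big)d\omega .
$$
The integrand becomes $WI_1+I_2$, where
\begin{align*}
 I_1&=\frac{Y'^2+YY''-2\sigma YY'/r}{\sigma+1}+\frac{\sigma Y^2}{2r^2}+2b\Big(2Y'-\frac{\sigma Y}r\Big)+2\sigma b^2,\\
 I_2&=\frac{\xi^4}4\frac d{dz}\Big(\frac{q\sinh z}{z^2}\Big)+b\,\xi^3\frac q{z^2}+(4-\xi^2)b^2 .
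\end{align*}
Let $\Upsilon=3+\cosh2z-\frac{2\sinh 2z}z$. Minimizing $I_1$ in $b$ and using $\sigma\ge2$, we obtain
$$
 I_1\ge\frac{\xi^2}{\sigma(\sigma+1)}\Big[\sigma\Big(\frac{\sinh2z}z-1\Big)-2\cosh^2z\Big]\ge-\frac{\xi^2}6\max\{\Upsilon,0\}.
$$
Since $r^2W<\frac32$ by Lemma \ref{l:U}(c), it follows that $4z^2\xi^{-4}WI_1\ge-\max\{\Upsilon,0\}$. Minimizing $I_2$ in $b$ and using $\xi\le1$, we obtain
$$
 \frac{4z^2}{\xi^4}I_2\ \ge\ z^2\frac d{dz}\Big(\frac{q\sinh z}{z^2}\Big)-\frac{q^2}{3z^2}
 \ =\ \Upsilon+\frac{9(\sinh^2z-z^2)-q^2}{3z^2}.
$$
The middle expression is positive, since $q/z^2$ is increasing and at most $\cosh z$, as its power series shows. The last expression exceeds $\Upsilon$. Indeed $(\sinh^2z-q^2)/z^2$ equals $1$ at $z=0$ and has derivative $4q^2/z^3$, so that $\sinh^2z-z^2>q^2$. Thus $WI_1+I_2>0$ for all $r>0$.

\medskip

\noindent{\bf Proof of (c).} Let $\xi>1$. The essential spectrum is positive, and by (a) there are at most two non-positive eigenvalues, with radial eigenfunctions. Let $\lambda^{(1)}\le\lambda^{(2)}$ be the first two min-max values of $H_\xi$. They are continuous, and for $\xi'>\xi$
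$$
 \lambda^{(i)}(\xi')-\lambda^{(i)}(\xi)\ge(\xi'-1)^2-(\xi-1)^2 .
$$
Both are negative for $\xi$ near $1$, by (b), and positive for large $\xi$. At $\xi=2$, formulas \eqref{eq:P2} and \eqref{eq:QAB} show that $Q_2$ is positive under the single constraint $\int uU^p=0$. Hence $\lambda^{(2)}(2)>0$. The identity $Q_\xi(f_1)=-\int n_1\,d\omega$ holds for all $\xi>0$, and $\int W\,d\omega>\int d\omega$. Hence $\lambda^{(1)}(\xi)<0$ for $\xi^2\le p+3$. We let $\xi_1$ be the zero of $\lambda^{(2)}$ and $\xi_2$ that of $\lambda^{(1)}$.

\medskip

\noindent{\bf Proof of (d).} The kernel of $H_0$ is spanned by $(\pa_1U,0)$, $(\pa_2U,0)$ and $(0,U)$, which lie in different invariant sectors. By second order perturbation theory the terms linear in $\xi$ vanish, and the coefficients of $\xi^2$ are
$$
 1-4\frac{\langle L_-^{-1}\pa_1U,\pa_1U\rangle}{\|\pa_1U\|^2}=\delta,\qquad
 1-4\frac{\langle L_+^{-1}U,U\rangle}{\|U\|^2}=-\delta .
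$$
Here we used $L_-(y_1U)=-2\pa_1U$, $L_+(aU+y\cdot\n U)=-2U$ and Pohozaev's identity.

\medskip

\noindent{\bf Proof of (e).} Fix $p_0\ge5$, with ground state $U_0$, and consider radial continuous functions with the norm $\sup|u|/U_0$. Near $(p_0,U_0)$, the map $(p,u)\mapsto u^p$ is analytic with values in the functions bounded by $Ce^{-2r}$. The operator $(1-\D)^{-1}$ sends these compactly into the first space. As $L_+$ has no radial kernel, the analytic implicit function theorem applies to $u=(1-\D)^{-1}u^p$. By uniqueness of the ground state, $W$ is analytic in $p$ with values in $L^\infty$. Near $\xi_2$ the simple eigenvalue $\lambda^{(1)}$ is then analytic in $(\xi,p)$, with positive $\xi$-derivative. So $\xi_2$ is analytic. The lower bound was obtained in (c). \rule{2mm}{2mm}

\subsection{The model operator on a large disc}

Let $Q_{\xi,R}$ and $\|\cdot\|_{\xi,R}$ be defined by the same integrals as before, restricted to $B_R$. Given $C_1>0$, set
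$$
 Q^\pm_\xi(f)=Q_{\xi,R}(f)\pm C_1\e^2\int_{B_R}(1+|y|^2)\big(|\n f|^2+(1+\xi^2)|f|^2\big).
$$
Given $K>0$, we call $f\in H^1(B_R;\R^2)$ {\em admissible} if either $\xi>K\e$, or $f$ is orthogonal in $L^2$ to $\chi_R\ker H_0$.

\begin{lem}\label{l:disc}
Let $p>5$ and $c_1,C_1>0$. There is $K$ such that the following holds for all small $\e$ and all $\xi\ge0$.

(a) $Q^-_\xi(f)\ge\e^2\|f\|^2_{L^2}$ for every admissible $f$ with zero radial part.

(b) If $|\xi-\xi_i|\ge c_1\e$ for $i=1,2$, there is $n(\xi)\le2$, equal to zero for large $\xi$, with two properties. Among radial admissible pairs, $Q_\xi^-\ge\e^2\|\cdot\|_{L^2}^2$ on a subspace of codimension at most $n(\xi)$, and $Q^+_\xi\le-\e^2\|\cdot\|_{L^2}^2$ on a subspace of $H^1_0(B_R;\R^2)$ of dimension $n(\xi)$.
\end{lem}

\begin{pf}
For large $\xi$ the claim is clear. By compactness it is enough to treat $\xi$ near a fixed $\xi_0$. If $0<\xi_0\le1$, let $e_1=(U^p,0)$ and $e_2=(U,-U)$. Otherwise let $(e_i)$ be an orthonormal basis of eigenfunctions for the non-positive spectrum of $H_{\xi_0}$. In both cases the $e_i$ decay exponentially, and $Q_{\xi_0}$ is strictly positive on their orthogonal complement in $\cH_{\xi_0}$. We claim that, for $\xi$ near $\xi_0$ and $R$ large,
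\begin{equation}\label{eq:coer}
 Q_{\xi,R}(f)\ge c\|f\|_{\xi,R}^2-C\sum_i\langle f,e_i\rangle_{L^2(B_R)}^2 .
\end{equation}

If not, there are $\xi_n\to\xi_0$, $R_n\to\infty$ and $f_n$ of norm one, with $\limsup Q_{\xi_n,R_n}(f_n)\le0$ and $\langle f_n,e_i\rangle\to0$. A subsequence converges weakly in $H^1_{loc}$ to some $f\in\cH_{\xi_0}$. The terms containing $W$ or $e_i$ pass to the limit, and the others are lower semicontinuous. So $f\perp e_i$ and $Q_{\xi_0}(f)\le0$, whence $f=0$. Then the first three terms in $\|f_n\|^2_{\xi_n,R_n}$ tend to zero. So does the fourth, because integration along rays gives
$$
 \int_{B_R}(1+|y|)^{-3}|f|^2\le C\int_{B_R}|\n f|^2+C\int_{B_1}|f|^2
$$
with $C$ independent of $R$. This contradiction proves \eqref{eq:coer}.

Both $|Q^\pm_\xi(f)-Q_{\xi,R}(f)|$ and $\e^2\|f\|_{L^2}^2$ are $O(\e^2R^5)\|f\|_{\xi,R}^2$. If $\xi_0\notin\{0,\xi_1,\xi_2\}$, the lemma therefore follows from \eqref{eq:coer}. The negative subspace is given by Proposition \ref{p:model}(b) when $\xi_0\le1$, and is spanned by the $\chi_Re_i$ when $\xi_0>1$. The same argument proves (a) near $\xi_1$ and $\xi_2$, where the $e_i$ are radial. It also covers $\xi\le K\e$, for any fixed $K$, with $n(\xi)=1$: admissible pairs are then orthogonal to $\ker H_0$ up to $O(e^{-cR})$.

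In the remaining cases $\xi_0\in\{0,\xi_1,\xi_2\}$, and $\|\cdot\|_{\xi,R}$ is uniformly equivalent to the $H^1$ norm. Continue the $e_i$ to orthonormal eigenfunctions $e_i(\xi)$ of $H_\xi$, with eigenvalues $\vartheta_i(\xi)$. They decay exponentially, uniformly in $\xi$, and \eqref{eq:coer} holds for them too. Write $f=\sum t_ie_i(\xi)+f^\perp$, with $f^\perp$ orthogonal to the $e_i(\xi)$ in $L^2(B_R)$. Boundary terms are $O(e^{-cR})$, and the weight $1+|y|^2$ costs only a constant on the $e_i(\xi)$. Hence
$$
 Q^-_\xi(f)\ge\sum(\vartheta_i-C\e^2)t_i^2+c\|f^\perp\|^2_{H^1},\qquad
 Q^+_\xi\Big(\chi_R\sum t_ie_i(\xi)\Big)\le\sum(\vartheta_i+C\e^2)t_i^2,
$$
with $C$ independent of $K$. By Proposition \ref{p:model}(c),(d), we have $|\vartheta_i|\ge c\e$ near $\xi_1,\xi_2$, and $|\vartheta_i|\ge cK^2\e^2$ for small $\xi>K\e$. Negative eigenvalues have radial eigenfunctions. We choose $K$ large and let $n(\xi)$ be the number of negative $\vartheta_i$.
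\end{pf}

\section{Invertibility and proof of the theorems}\label{s:proof}

Let $p\in(5,\infty)\setminus\Sigma$. Then $c_1=\frac12\min_i{\rm dist}(\xi_i,\Z)$ is positive. We consider only large $m$ such that
\begin{equation}\label{eq:m}
 {\rm dist}(m\xi_1,\Z)\ge c_1,\qquad{\rm dist}(m\xi_2,\Z)\ge c_1 .
\end{equation}
This holds whenever $(m-1)(\xi_1,\xi_2)$ is within $c_1$ of the origin of $\R^2/\Z^2$. By the recurrence of translations of the torus, these integers have bounded gaps.

\subsection{The linearized operator}

Let $\mathcal Q$ be the second variation of $J_{\bar\mu}$ at $\bar\psi$, and let $\mathbb L$ be the associated operator. In $\cD$, write $\hat\phi=u+iv$ as in \eqref{eq:pair}. By Proposition \ref{p:app}(c), the contribution of $\cD$ to $\mathcal Q(\phi)$ differs from \eqref{eq:Q0}, integrated over the tube, by at most
\begin{equation}\label{eq:err}
 C_1\e^2\iint(1+|y|^2)\big(|\n_{x,y}\hat\phi|^2+|\hat\phi|^2\big),
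\end{equation}
with $C_1$ independent of $t$ and $m$. Let $K$ be given by Lemma \ref{l:disc}. Let $\mathcal V$ be the finite-dimensional space of vector fields along $\bar\g$ whose components $X^0,X^1,X^2$ contain only frequencies of modulus at most $K$ in $s$.

\begin{pro}\label{p:inv}
For every $t\in\overline\cU$ and $F\in L^2(M;\C)$ there are $\phi$ and $X\in\mathcal V$ with
$$
 \mathbb L\phi=F+\cZ[X],\qquad\|\phi\|_{H^2}+\|X\|_{L^2}\le C\e^{-D}\|F\|_{L^2}.
$$
\end{pro}

\begin{pf}
Let $\mathcal X$ be the space of $H^1$ functions, vanishing on $\pa M$, which are $L^2$-orthogonal to $\cZ[\mathcal V]$. We show that $\mathcal Q$ restricted to $\mathcal X$ has no eigenvalue in $(-c\e^4,c\e^4)$. By the min-max principle it suffices to find, for some $n$, a subspace of dimension $n$ on which $\mathcal Q\le-c\|\cdot\|_{L^2}^2$, and one of codimension at most $n$ on which $\mathcal Q\ge c\e^4\|\cdot\|_{L^2}^2$.

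{\em Inside the tube.} We complexify $(u,v)$, split the functions of $y$ into eigenspaces of the holonomy, and expand in Fourier series in $x$. This diagonalizes \eqref{eq:Q0} and \eqref{eq:err}, so that $\mathcal Q$ lies between the sum of the forms $Q_\xi^-$ and the sum of the forms $Q^+_\xi$. By \eqref{eq:pair}, membership in $\mathcal X$ means that every mode is admissible.

The holonomy acts trivially on radial functions. Their wave numbers thus lie in $\e\Z$, and by \eqref{eq:m} they are at distance at least $c_1\e$ from $\pm\xi_1,\pm\xi_2$. Also, $\|\phi\|_{L^2(\cD)}$ is comparable to $\e\|\hat\phi\|_{L^2}$. Let $n_{in}=\sum_{\xi\in\e\Z}n(|\xi|)$. Lemma \ref{l:disc} provides an $n_{in}$-dimensional space of functions in $\mathcal X$, supported in $\overline\cD$, on which $\mathcal Q\le-c\|\phi\|_{L^2}^2$. It also provides $n_{in}$ linear conditions under which the contribution of $\cD$ is at least $c\|\phi\|^2_{L^2(\cD)}$.

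{\em Outside the tube.} Here the integrand of $\mathcal Q$ is $|\n\phi|^2+V|\phi|^2$. Suppose first that $-\D_g+V$ is invertible, and let $n_{out}$ be the real dimension of the negative space of $-\D_{g_{\bar\mu}}+V$. A curve has zero capacity in dimension three. Multiplying the negative eigenfunctions by logarithmic cutoffs, we get an $n_{out}$-dimensional space of functions vanishing on $\cD$, on which $\mathcal Q\le-c\|\phi\|^2_{L^2}$.

Conversely, if $\phi$ is orthogonal on $M\setminus\cD$ to these eigenfunctions, then
$$
 \int_{M\setminus\cD}|\n\phi|^2+V|\phi|^2\ge c\int_{M\setminus\cD}|\phi|^2 .
$$
This is proved as in \cite{rt}. There are uniformly bounded extension operators $H^1(M\setminus\cD)\to H^1(M)$: in each normal disc, subtract the mean over $R<|y|<2R$, reflect, cut off, and add the mean back. If the inequality failed along a sequence, with $t$ converging, the normalized extensions would subconverge weakly in $H^1$ and strongly in $L^2$. The limit would be non-zero, orthogonal to the negative space of the limit operator, and of non-positive energy. This contradicts invertibility.

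The two negative subspaces have disjoint supports, so we can take $n=n_{in}+n_{out}$.

If instead $V\equiv0$, we take $n=n_{in}$. Under the $n_{in}$ conditions we have $\mathcal Q(\phi)\ge c\|\phi\|_{L^2(\cD)}^2$, and hence
$$
 \|\n\phi\|^2_{L^2(M)}\le\mathcal Q(\phi)+C\e^{-2}\|\phi\|^2_{L^2(\cD)}\le C\e^{-2}\mathcal Q(\phi).
$$
Since $\cD$ has volume at least $c\e^2$, Poincar\'e's inequality gives $\|\phi\|^2_{L^2(M)}\le C\e^{-4}\mathcal Q(\phi)$.

The spectral gap yields $\phi\in\mathcal X$ and $X\in\mathcal V$ with $\mathbb L\phi=F+\cZ[X]$ and $\|\phi\|_{L^2}\le C\e^{-4}\|F\|_{L^2}$. Testing the equation with $\cZ[X]$ bounds $X$, and elliptic regularity then bounds $\phi$ in $H^2$.
\end{pf}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:nd}}

{\em Step 1: exact solutions for the metrics $g_\mu$.} We restrict $\mathcal F_t$ to functions with $\langle\phi,\cZ[\tau]\rangle=0$. Then $\mathcal F'$ is Fredholm of index zero.

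We construct an approximate right inverse. Given $(F,b)$, Proposition \ref{p:inv} solves the first component up to a term $\cZ[X]$. Unit elements of $\mathcal V$ extend to vector fields on $M$ which are bounded in $C^\infty$. So Proposition \ref{p:app}(b) lets us cancel $\cZ[X]$, and then adjust the second component to $b$. Finally we restore the constraint by adding a multiple of $(i\bar\psi,0,0)$, whose image $(iS_{\bar\mu}(\bar\psi),0)$ is negligible. Working with a basis of $\mathcal V$, we obtain a linear operator $\mathcal R$ with
$$
 \|\mathcal R\|\le C\e^{-D},\qquad\|\mathcal F'\mathcal R-{\rm Id}\|\le C\e^{N-D}.
$$
For $N$ large, $\mathcal F'$ is therefore onto. It is then invertible, and its inverse has norm $O(\e^{-D})$.

Since $H^2(M)\subset L^\infty(M)$, the map $\mathcal F_t$ is of class $C^2$, with second derivatives $O(\e^{-D})$ on the unit ball around $(0,\bar\mu,0)$. We now fix $N$ large compared with the exponents $D$. By Proposition \ref{p:app}(a) and the contraction principle, $\mathcal F_t$ has a unique zero $(\phi,\mu(t),\nu)$ within distance $\e^{N/2}$ of $(0,\bar\mu,0)$. Put $\psi^t=\bar\psi+\phi$. Testing the first equation with $i\psi^t$ gives $\nu=0$. Thus, for every $t\in\overline\cU$,
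\begin{equation}\label{eq:sol}
 S_{\mu(t)}(\psi^t)=0,\qquad\e^{1-\delta}(\pa_\mu J_\mu)|_{\mu=\mu(t)}(\psi^t)=t+\frac{\mu(t)}\Lambda .
\end{equation}
Schauder estimates give $\psi^t\in C^2$. When $d=0$ this proves Theorem \ref{t:nd}, since \eqref{eq:energy} and \eqref{eq:prof} follow from \eqref{eq:JE} and Proposition \ref{p:app}(c).

\medskip

\noindent{\em Step 2: return to the metric $g$.} Define
$$
 e(t)=\e^{1-\delta}J_{\mu(t)}(\psi^t)-\mu(t)\cdot t-\frac{|\mu(t)|^2}{2\Lambda}.
$$
The construction depends on the parametrization $\g_t$. By uniqueness at each step, a translation of $s$ multiplies $\psi^t$ by a constant phase, and $s\mapsto-s$ replaces it by its complex conjugate. Neither changes $\mu(t)$ or the energy. Hence $e$ is well defined on $\overline\cU$. By the implicit function theorem $(\psi^t,\mu(t))$ can locally be chosen $C^1$ in $t$, and \eqref{eq:sol} gives
$$
 \n e(t)=-\mu(t).
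$$

By \eqref{eq:JE}, $e\to e_0$ uniformly as $m\to\infty$. By Proposition \ref{p:red}(b), for large $m$ the minimum of $e$ on $\overline\cU$ is attained at an interior point $t_m$. There $\mu(t_m)=0$, so $\psi_m=\psi^{t_m}$ solves \eqref{eq:P} for the original metric. Finally $e_0(t_m)\to G_*$, so the corresponding curves $\bar\g$ approach $\cK$. Formulas \eqref{eq:energy} and \eqref{eq:prof} follow as in Step 1. \rule{2mm}{2mm}

\section{Appendix}

Here we prove the pointwise bounds on the ground state that were used in Section \ref{s:model}.

\begin{lem}\label{l:U}
Let $p\ge5$, and let $\Pi$ be as in \eqref{eq:Pi}. For every $r>0$,
$$
 (a)\ \ \kappa<1;\qquad(b)\ \ h>\tfrac12\min\{r,1\};\qquad(c)\ \ r^2W<\tfrac32;\qquad(d)\ \ \Pi>(p-1)W+\tfrac23 .
$$
\end{lem}

\begin{pf}
If $\kappa\ge1$ at some point, \eqref{eq:ric} forces $\kappa$ to blow up at a finite radius. This proves (a). The other bounds rest on three observations.

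{\em The function $h/r$ is decreasing.} For $\varphi=h/r$, \eqref{eq:ric} gives $2\varphi(0)=W(0)-1$ and
$$
 (r^3U^2\varphi')'=r^3U^2\varphi\,\big(2\varphi-(p-1)W\big).
$$
So $\varphi'<0$ near zero. At a first positive zero of $\varphi'$ we would have $2\varphi\ge(p-1)W$. As $W$ decreases, both $2\varphi-(p-1)W$ and $\varphi'$ would be positive from there on. This is impossible, since $\varphi\to0$.

{\em The function $j=h^2-1+\frac{2W}{p+1}$ is positive and decreasing.} From the equation for $U$,
\begin{equation}\label{eq:j}
 U^2j=\int_r^\infty\frac{2U'^2}\varrho\,d\varrho,\qquad r^2U^2j=\int_r^\infty2\varrho\,U^2\Big(1-\frac{2W}{p+1}\Big)d\varrho .
\end{equation}
The first formula expresses $j(r)$ as an average of $h(\varrho)/\varrho$ over $\varrho>r$. Hence $0<j<h/r$ and $j'=2h(j-h/r)<0$. We also see that $(rh)'=r(h^2-1+W)>0$.

{\em Bounds for $r\ge2$.} The operator $L_+$ is non-negative in the angular mode $1$. Testing it with $y_1(r-|y|)_+$ gives $pW(r)\le1+15r^{-2}$. So for $r\ge2$
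\begin{equation}\label{eq:W}
 W\le\frac15+\frac3{2r}<1,\qquad h^2\ge1+j-\frac W3 .
\end{equation}
Multiplying the two formulas in \eqref{eq:j} and using the Cauchy--Schwarz inequality, we get $r^2j^2\ge1-\frac{2W}{p+1}$. Therefore
\begin{equation}\label{eq:jlow}
 j>\frac4{5r}\quad\hbox{for }r\ge2,\qquad\qquad j>\frac25\quad\hbox{for }r\le2 .
\end{equation}

By \eqref{eq:W} and \eqref{eq:jlow}, $h^2>\frac23$ for $r\ge2$ and $h(2)>1$. Since $h/r$ decreases, (b) follows.

At a maximum point of $r^2W$ we have $rh=\frac2{p-1}\le\frac12$. The inequalities $(h/r)'\le0$ and $j>0$ give respectively
$$
 r^2W\le2rh+r^2(1-h^2),\qquad r^2(1-h^2)<\tfrac13r^2W .
$$
Together they imply (c).

To prove (d), recall that $\eta=\frac1{p+1}$ and $k=p+1-\eta$. We have
\begin{equation}\label{eq:T}
 \Pi-(p-1)W=kj-\eta\,\frac{p-1}{p+1}\,W+\eta kh^2-\frac{2\eta h}r .
\end{equation}
For $r\ge2$ we use $k>5$, $\eta\le\frac16$, $\frac{35}{36}\le\eta k\le1$ and $h<\frac54$. By \eqref{eq:W} and \eqref{eq:jlow}, the right-hand side exceeds
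$$
 \frac4r+\frac{35}{36}-\frac W2-\frac5{12r}\ \ge\ \frac{35}{36}-\frac1{10}+\frac1r\Big(4-\frac34-\frac5{12}\Big)\ >\ \frac23 .
$$
For $r\le2$ we use the inequality $2h/r\le W+ph^2$. It is trivial where $prh\ge2$. Elsewhere, since $(r^2U^p)'=rU^p(2-prh)$ and $rh$ increases,
$$
 r^2U^p\ge(2-prh)\int_0^r\varrho\,U^p\,d\varrho\ge(2-prh)\,rhU,
$$
which is the same inequality. Inserting it in \eqref{eq:T}, we find
$$
 \Pi-(p-1)W\ \ge\ pj+\frac p{p+1}(h^2-1)+\eta(1-\eta)h^2\ >\ 5\cdot\frac25-1\ >\ \frac23 .
$$
This completes the proof.
\end{pf}

\end{document}
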